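\documentclass[reqno]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\F}{\mathcal F}
\newcommand{\K}{\mathcal K}
\newcommand{\one}{\mathbf 1}

\begin{document}
\title[Uniqueness of the Kolmogorov-Zakharov spectrum]{On the Uniqueness of the
Kolmogorov-Zakharov Spectrum for the Nonlinear Schr\"odinger Equation.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the steady states of the isotropic kinetic equation of weak turbulence
for the cubic Schr\"odinger equation in three dimensions. We prove that the
Kolmogorov-Zakharov spectra $K\omega^{-7/6}$ are the only nonnegative stationary
solutions whose collision integral converges absolutely. We also prove that
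forced and damped steady states which carry a particle flux $J>0$ to the origin
behave there as $(J/c_K)^{1/3}\omega^{-7/6}$, where $c_K$ is a universal
constant. This holds for the Nordheim equation as well. No smallness and no
comparison with a power law are assumed.
\end{abstract}

\maketitle

\section{Introduction}

The theory of weak turbulence replaces a weakly nonlinear wave equation by a
kinetic equation for the wave spectrum. Its best known prediction concerns
systems kept far from equilibrium by a force. At frequencies where neither
forcing nor damping acts, the steady spectrum should be an explicit power law,
the Kolmogorov-Zakharov spectrum, with an amplitude determined by the flux alone
(cf. \cite{DNPZ}, \cite{ZLF}).

These power laws are found by inserting an ansatz in the equation, and this does
not explain why the system should select them. A homogeneous equation might also
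have solutions with constant flux which oscillate around the power law on a
logarithmic scale. For the Smoluchowski equation with certain kernels such
solutions do exist (cf. \cite{FLNV}). We prove in this paper that they do not
exist for the inverse cascade of the Schr\"odinger equation
$i\partial_tu=-\Delta u+\varepsilon|u|^2u$ in three dimensions.

The kinetic equation for this model has been derived rigorously in \cite{DH}. We
consider isotropic spectra and write $x$ for the frequency $\omega=|k|^2$. The
equation is then $\sqrt x\,\partial_tf=Q(f)$, with
\begin{equation}\label{Q}
Q(f)(x_1)=\iint\Phi\,\big[(f_1+f_2)f_3f_4-(f_3+f_4)f_1f_2\big]\,dx_3dx_4 .
\end{equation}
Here $f_j=f(x_j)$, $x_2=x_3+x_4-x_1$, $\Phi=\min_j\sqrt{x_j}$, and all the
frequencies are positive. The Kolmogorov-Zakharov spectra of the inverse cascade
are the multiples of
\[
f_*(x)=x^{-7/6}.
\]

\subsection{Main results}
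Following \cite{BZ}, we call a spectrum \emph{local} if the terms in \eqref{Q}
converge separately. The results of the paper are the following.

\subsubsection{Stationary solutions.}\hfill\break

\textbf{1.} Every nonnegative local solution of $Q(f)=0$ in $(0,\infty)$ is a
multiple of $f_*$ (cf. Theorem \ref{T1}).

\textbf{2.} Every local steady state with forcing and damping which is bounded
away from the origin and carries a particle flux $J>0$ to the origin satisfies
$x^{7/6}f(x)\to(J/c_K)^{1/3}$ as $x\to0$ (cf. Theorem \ref{T2}). The forcing may
have any size and shape. If forcing and damping vanish in an interval $(0,r_0)$,
then $J>0$ unless $f$ vanishes there too.

\subsubsection{Qualitative properties used in the proofs.}\hfill\break

\textbf{3.} These solutions lie between two positive multiples of $f_*$
(cf. Proposition \ref{apriori}).

\textbf{4.} The collision operator satisfies a maximum principle for the quantity
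$\sup_{x<y}f(y)/f(x)$, at any distance from equilibrium (cf. Proposition
\ref{two}). It forces the solutions to be monotone.

\textbf{5.} A monotone solution with constant flux which touches $f_*$ from above
has the same flux as $f_*$ (cf. Proposition \ref{touch}).

\medskip
The Cauchy problem for \eqref{Q} was studied by Escobedo and Vel\'azquez in
\cite{EV2}. They classified the equilibria of finite mass, and showed that the
Kolmogorov-Zakharov spectra are weak solutions with a non interacting condensate.
Among their open problems is whether weak solutions of that type behave like
$x^{-7/6}$ near the origin, which they expected only in an averaged sense.
Theorem \ref{T2} gives a pointwise answer for steady states.

The earlier constructions of solutions with this behavior are perturbative. The
linearization around $f_*$ was analysed in \cite{BZ}, \cite{EMV1}, and solutions
for short times, with data already asymptotic to a multiple of $f_*$, were
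obtained in \cite{EMV2}. The closest work is that of Collot, Dietert and Germain
\cite{CDG}. They construct steady states near $f_*$ for small forces, obtain
their asymptotics at the origin, and prove uniqueness in a neighbourhood of
$f_*$. They also propose, as part of a static scenario, that steady states driven
by a general force have the tail $x^{-7/6}$ at the origin. We prove that this
tail is the only possibility, for forces of any size. Numerical evidence for the
spectrum and for its constant is given in \cite{ZSKN}. Stability for the
evolution problem, which we do not address, is the subject of \cite{CKN},
\cite{W}.

The main difficulty is that the linearization of $Q$ at $f_*$ has no maximum
principle. Particles added at very small frequencies make $f$ decrease at larger
ones. We overcome this by combining the equation at a contact point $x=1$ with
the constancy of the flux at all smaller scales. In effect we test the equation
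with $\delta_1-\frac65(x^{1/3}-x)_+$. The resulting cubic expression has a sign
for monotone spectra, and this is the reason for proving monotonicity first.

Several tools come from elsewhere. The positivity of the kernel \eqref{Gr} is the
monotonicity formula of \cite{Lu}, \cite{EV1}, \cite{EV2}, and the sign of the
loss rate $A$ is also in \cite{EV2}. The instability of concentrated spectra,
used in Lemma \ref{mass}, underlies the blow-up proof in \cite{EV1}. Lemma
\ref{ground} is a ground state inequality of the usual type (cf. \cite{FS}).
Comparing a nonlocal equation at two points is in the spirit of \cite{KNV}.

\subsection{Relation with the Nordheim equation}
The Nordheim equation for bosons is obtained by adding
$\iint\Phi\,(f_3f_4-f_1f_2)$ to \eqref{Q}. These two terms act near the origin as
a bounded source and a bounded damping, so Theorem \ref{T2} covers its steady
states too (cf. Remark \ref{rem}).

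\subsection{Plan of the paper.}
Section 2 contains the definitions and the two theorems. The a priori estimates
are proved in Section 3 and monotonicity in Section 4. In Section 5 we classify
the monotone solutions and complete the proofs. Section 6 lists some open
problems, and Section 7 contains two elementary lemmas.

\section{Stationary solutions.}

All spectra are measurable and nonnegative. We write $f_q=f(q)$,
$a\wedge b=\min(a,b)$, $a\vee b=\max(a,b)$, and $\langle\cdot,\cdot\rangle$ for
the product of $L^2(0,\infty)$.

\subsection{Local spectra.}

\begin{definition}
A spectrum $f$ is local if
\[
I_r=\iint_{q<p}\sqrt{q\wedge r}\,f_qf_p\,dq\,dp<\infty
\]
for some, and then for every, $r>0$.
\end{definition}

This is the condition for the convergence of $\iint\Phi f_2f_3$, and it implies
that of $\iint\Phi f_3f_4$. It also implies that $\int_r^\infty f$ and
$\int_0^r\sqrt xf$ are finite. The power $x^{-\nu}$ is local if and only if
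$1<\nu<5/4$. In particular the Rayleigh-Jeans spectra are not local.

We split $Q(f)=G-fA$, where
\[
G=\iint\Phi f_2f_3f_4,\qquad A=\iint\Phi\,(f_2f_3+f_2f_4-f_3f_4),
\]
and we write $G[f]$, $A[f]$ when the spectrum must be specified. For $q<p$ and
$d=p-q$ let
\begin{gather*}
W_+=\sqrt{x\wedge q},\qquad W_-=\sqrt{(x-d)_+\wedge q},\qquad
W_0=\sqrt{x\wedge q\wedge(p+q-x)_+},\\
\K_{qp}\psi(x)=W_0\psi(p+q-x)+W_+\psi(x+d)+W_-\psi(x-d),\\
a_{qp}(x)=W_++W_--W_0 .
\end{gather*}
The operator $\K_{qp}$ is symmetric in $L^2$. We have $W_0=W_+$ for $x<p$, and
$W_+=W_-=\sqrt q$ for $x>p$. Hence $0\le a_{qp}\le2\sqrt{q\wedge x}$, and
$a_{qp}(x)=0$ if $d\ge x$. Changes of variables give
\begin{equation}\label{pairs}
A=2\iint_{q<p}f_qf_p\,a_{qp},\qquad G=\frac23\iint_{q<p}f_qf_p\,\K_{qp}f .
\end{equation}
In the second formula each of the three variables $x_2,x_3,x_4$ appears once as
the argument of the last factor $f$. If we always select the largest one, we get
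\begin{equation}\label{largest}
G(x)=2\iint_{z<q}f_zf_q\,\K_{zq}(f\one_{(q,\infty)})(x)\,dz\,dq ,
\end{equation}
and here that argument is at least $x/2$. In particular
$\int_r^{2r}G\le CI_r\int_{r/2}^\infty f$, so that $Q(f)$ is locally integrable.

\subsection{Fluxes.}
Let $\varphi\in C^2_c(0,\infty)$. Symmetrizing as in \cite{EV2} and writing
$w=z+q-p$, we obtain
\begin{multline*}
\int\varphi\,Q(f)=2\iiint_{z<q<p}f_zf_qf_p\Big\{\sqrt z\,\big[\varphi(p+q-z)
+\varphi(p-q+z)-2\varphi(p)\big]\\
+\sqrt{w_+}\,\big[\varphi(p)+\varphi(w)-\varphi(q)-\varphi(z)\big]\Big\}.
\end{multline*}
Since $\varphi(x)=\int\varphi''(r)(r-x)_+dr$, this means that $Q(f)=\F''$ in the
sense of distributions, where
\begin{gather}
\F(r)=\F[f](r)=\iiint_{z<q<p}\mathcal G_r\,f_zf_qf_p,\notag\\
\mathcal G_r=2\sqrt z\,(q-z-|p-r|)_++2\sqrt{w_+}\,\min(r-w,\,p-q,\,p-r)_+ .
\label{Gr}
\end{gather}
We have $0\le\mathcal G_r\le4r\sqrt{z\wedge r}\,\one_{\{p>r/2\}}$, whence
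\begin{equation}\label{Fbound}
\F(r)\le4rI_r\int_{r/2}^\infty f .
\end{equation}
Thus $\F$ is continuous and $\F(0^+)=0$. By homogeneity
\[
\F[f_*](r)=c_Kr,\qquad c_K=\F[f_*](1)\in(0,\infty),
\]
and therefore $Q(f_*)=0$. The constant $c_K$ is $-J_n[G_0](1)$ in the notation of
\cite{EV2}.

We consider steady states with a source $s$ and a damping $\gamma$:
\begin{equation}\label{eq}
Q(f)+s-\sqrt x\,\gamma f=0\quad\text{a.e. in }(0,r_0),\qquad
0\le s\le C,\quad|\gamma|\le C .
\end{equation}
For a local solution $\F''$ is integrable near the origin, so the limit
\[
J=\F'(0^+)=\lim_{r\to0}\F(r)/r\ge0
\]
exists. If $\varphi(0)\neq0$, the symmetrized expression above equals
$\int\varphi''\F=\int\varphi\,Q(f)+J\varphi(0)$. Hence $J$ is the number of
particles which reach the origin per unit of time. If $s=\gamma=0$, then
$\F(r)=Jr$ in $(0,r_0)$. Since $\F>0$ at the density points of $\{f>0\}$, in this
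case $J>0$ unless $f=0$ a.e. in $(0,r_0)$.

\subsection{Statement of the results.}

\begin{theorem}\label{T1}
Let $f$ be local and suppose that $Q(f)=0$ a.e. in $(0,\infty)$. Then
$f(x)=Kx^{-7/6}$ a.e., for some $K\ge0$.
\end{theorem}

\begin{theorem}\label{T2}
Let $f$ be local and bounded in $[r,\infty)$ for every $r>0$. Suppose that
\eqref{eq} holds for some $r_0>0$ and that $J>0$. Then, after modifying $f$ in a
null set,
\[
\lim_{x\to0}x^{7/6}f(x)=(J/c_K)^{1/3}.
\]
\end{theorem}

\begin{remark}\label{rem}
No equation is imposed for $x>r_0$, so forcing and damping there are arbitrary.
For the Nordheim equation we take $s=\iint\Phi f_3f_4\le2I_{r_0}$ and
$\gamma=x^{-1/2}\iint\Phi f_2\le\int(\sqrt{r_0p}+p)f_p\,dp$, which is finite if
the energy is finite. Taking $\gamma=\partial_tf/f$, the theorem also applies to
a time dependent solution at any time when this quotient is bounded near the
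origin.
\end{remark}

\section{A priori estimates.}

In Sections 3 and 4, $f$ is either a nonzero solution as in Theorem \ref{T1} (the
\emph{global case}) or a solution as in Theorem \ref{T2} (the \emph{forced
case}). In both cases $J>0$. In the global case we put $r_0=\rho=\infty$. In the
forced case $\rho$ is a small positive number, which will be decreased finitely
many times. The constants $c,C>0$ may depend on $f$, but not on the scale under
consideration.

\begin{proposition}\label{apriori}
We have $cf_*\le f\le Cf_*$ a.e. in $(0,\rho)$.
\end{proposition}

The rescaled spectrum $f^\lambda(x)=\lambda^{7/6}f(\lambda x)$ has
$\F[f^\lambda](r)=\F(\lambda r)/\lambda$. It solves \eqref{eq} in
$(0,r_0/\lambda)$ with $s,\gamma$ replaced by $\lambda s(\lambda x)$ and
$\lambda^{1/3}\gamma(\lambda x)$.

\subsection{A ground state inequality.}
We first notice that $f>0$ a.e. in $(0,r_0)$. It does not vanish identically
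there, since otherwise \eqref{Fbound} would give $\F(r)\le Cr^{3/2}$. Next, $G>0$
near any density point of $\{f>0\}$, because a convolution of indicator functions
is continuous. Moreover $G>0$ in $(2a-b,2b-a)\cap(0,\infty)$ if $f>0$ a.e. in
$(a,b)$. By \eqref{eq}, $f>0$ a.e. where $G>0$, and the claim follows by
iteration.

\begin{lemma}\label{ground}
Let $D\subset(0,r_0)$ be bounded and measurable, and let $\psi\ge0$ be bounded
and vanish outside $D$. Then
\begin{equation}\label{gs}
\iint_{\substack{q<p\\ q,p\notin D}}f_qf_p\langle\psi,\K_{qp}\psi\rangle\le
\iint_{q<p}f_qf_p\langle\psi,a_{qp}\psi\rangle
+\frac12\int\psi^2\sqrt x\,|\gamma| .
\end{equation}
\end{lemma}

\begin{proof}
Keeping in $G$ only the triples with exactly one member in $D$, we obtain
\[
f(A+\sqrt x\gamma)\ge G\ge2\iint_{q<p,\ q,p\notin D}f_qf_p\,\K_{qp}(f\one_D).
\]
We multiply by $\psi^2/f$, integrate, and use the symmetry of $\K_{qp}$ together
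with $\psi_x^2f_y/f_x+\psi_y^2f_x/f_y\ge2\psi_x\psi_y$.
\end{proof}

\subsection{Estimate of the mass.}

\begin{lemma}\label{mass}
We have $\int_r^\infty f\le Cr^{-1/6}$ for $r<\rho$.
\end{lemma}

\begin{proof}
It is enough to bound $m(\lambda)=\int_1^2f^\lambda$ for $\lambda<\rho$. Suppose
that $m(\lambda_n)\to\infty$; in the forced case $\lambda_n\to0$. Let
$f^n=f^{\lambda_n}/m(\lambda_n)$. Then $\int_1^2f^n=1$, the damping coefficient
of $f^n$ tends to zero, and $\F[f^n]\to0$ uniformly in $(0,4)$. Integrating the
first term of \eqref{Gr} over $0<r<4$ we get
\begin{equation}\label{degenerate}
\iiint_{z<q<p}\sqrt z\,\big(q-z-(p-4)_+\big)_+^2\,f^n_zf^n_qf^n_p\to0 .
\end{equation}
Along a subsequence $f^n\one_{[1,2]}$ converges weakly. Let $x_0$ be a point in
the support of the limit. For a small $\eta>0$ put $U=[x_0-\eta,x_0+\eta]$. The
interval $U'$ with the same center and half the length carries a mass bounded
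from below. Restricting \eqref{degenerate} to $q,p\in U'$, and then to $z\in U'$,
we obtain
\begin{equation}\label{conc}
\int_0^{x_0-\eta}\sqrt z\,f^n_z\,dz\to0,\qquad
\iint_{x_0+\eta<q<p<q+1}f^n_qf^n_p\to0 .
\end{equation}
In particular $\int_{x_0+\eta}^4f^n\to0$, and $m_n=\int_Uf^n\ge1-o(1)$.

We apply \eqref{gs} to $f^n$ with $D=(1/4,1/2)$ and a fixed nonzero
$\psi\in C^1_c(D)$. There are three kinds of pairs.

If $p<1/8$, then
$\langle\psi,(\K_{qp}-a_{qp})\psi\rangle
=-\sqrt q\,\|\psi(\cdot+d)-\psi\|_2^2\ge-C\sqrt{qp}$.
By \eqref{conc} these pairs contribute $o(1)$.

If $q,p\in U$ and $\eta$ is small, then
\[
\langle\psi,(\K_{qp}-a_{qp})\psi\rangle\ge
\int\sqrt x\,\big(2\psi(x)\psi(x+d)-\psi(x)^2\big)dx\ge c .
\]

For the other pairs we discard the left side of \eqref{gs} and use
$\langle\psi,a_{qp}\psi\rangle\le C\sqrt{q\wedge1}\,\one_{\{d\le1/2\}}$. They
have $p\ge1/8$ and a member outside $U$, so by \eqref{conc} they contribute
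$o(1)(1+m_n)$.

Therefore $cm_n^2\le o(1)(1+m_n)$, a contradiction.
\end{proof}

Summing over dyadic intervals we deduce that $\int_0^r\sqrt xf\le Cr^{1/3}$ and
$A(r)\le4I_r\le Cr^{1/6}$ for $r<\rho$. In the same way we obtain the following
estimate of the tails, for $L\ge4$ and $Lr<\rho$:
\begin{equation}\label{tails}
\parbox{0.82\textwidth}{the pairs or triples with a member outside $[r/L,Lr]$
contribute at most $CL^{-1/6}$ to $r^{-1/6}I_r$, to $\int_r^{2r}G$ and to
$\F(r)/r$.}
\end{equation}

Let $0\le h_n\le f^{\lambda_n}$, with $\lambda_n\to0$ in the forced case. A
subsequence converges vaguely in $(0,\infty)$ to a measure. By \eqref{tails} and
the continuity of the kernels, $A[h_n]$ and $\F[h_n]$ converge locally uniformly,
and $G[h_n]$ vaguely, to the same expressions for the limit. For measures, an
integral over ordered pairs or triples means $1/2$ or $1/6$ of the integral of
the symmetrically extended kernel.

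\subsection{Lower bound.}
We prove that $f^\lambda\ge c$ a.e. in $[1/2,1]$, uniformly in $\lambda<\rho$. In
this subsection we write $f$ for $f^\lambda$. We may assume $\F(1)\ge J/2$, and
then \eqref{tails} gives $\int_{1/L}^Lf\ge c$ for a fixed $L$.

Let $\beta(x)=(1-x)_+^2$. The function $(\K_{qp}-a_{qp})\beta$ equals
\[
W_0\big(\beta(p+q-x)+\beta(x)\big)+W_+\big(\beta(x+d)-\beta(x)\big)
+W_-\big(\beta(x-d)-\beta(x)\big).
\]
For $x<p$ this is at least $W_+\beta(x+d)$, because $W_0=W_+$ and $\beta$
decreases. For $x>p$ it is nonnegative, because $W_+=W_-$ and $\beta$ is convex.
Hence $k(q,p)=\langle\beta,(\K_{qp}-a_{qp})\beta\rangle$ is nonnegative, and it
is bounded from below if $q,p\in[1/L,L]$ and $d\le1/2$. It follows that
$\iint kf_qf_p\ge c_1>0$.

Let $D=\{x<1:f(x)\le\epsilon\}$, and suppose that $|(0,1)\setminus D|\le\epsilon$.
We use \eqref{gs} with $\psi=\beta\one_D$. Replacing $\psi$ by $\beta$ changes
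the integrands by at most $C\epsilon\sqrt{q\wedge1}\,f_qf_p$. The pairs with a
member in $D$ contribute at most $C\epsilon$ to $I_1$. Thus $c_1\le C\epsilon$ in
the global case and $c_1\le C\epsilon+C\lambda^{1/3}$ in the forced case. This is
false if $\epsilon$, and in the forced case $\rho$, are small. We fix such an
$\epsilon$. Then $E=\{f>\epsilon\}\cap[\epsilon/2,1]$ has measure at least
$\epsilon/2$.

For any small $\eta$ there is an interval $U\subset[\epsilon/2,1]$ of length
$\eta$ with $|E\cap U|\ge\epsilon\eta/4$. Let $u$ be the uniform probability
density on $E\cap U$, and $\varrho=u*u(-\cdot)$. Restricting $G$ to
$x_2,x_3\in E\cap U$, and using $A+\sqrt x\gamma\le C$, we obtain
\[
f\ge c(\eta)\,\varrho*f\quad\text{a.e. in }[\epsilon/4,2].
\]
By Lemma \ref{clt} there is $N$, depending only on $\epsilon$, such that
$\varrho^{*N}\ge c$ in $[-\eta,\eta]$. We choose $\eta\le\epsilon/(8N)$ and
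iterate $N$ times. This gives $f(x)\ge c\int_{x-\eta}^{x+\eta}f$ for a.e.
$x\in[3\epsilon/8,3/2]$. Therefore $f\ge c$ in $U$, and in a bounded number of
steps of length $\eta/2$ this bound propagates to $[1/2,1]$.

Returning to the original solution, we have proved that $f\ge cf_*$ a.e. in
$(0,\rho)$. By \eqref{pairs} this also gives $A+\sqrt x\gamma\ge cx^{1/6}$ there,
after decreasing $\rho$.

\subsection{Upper bound.}

\begin{lemma}\label{UI}
We have $\sup_{r<\rho}r^{1/6}\int_r^{2r}f\one_{\{f>Hf_*\}}\to0$ as $H\to\infty$.
\end{lemma}

\begin{proof}
Otherwise there are $f^n=f^{\lambda_n}$ and $H_n\to\infty$ such that
$\int_1^2f^n\one_{\{f^n>H_nf_*\}}\ge c$. In the forced case $\lambda_n\to0$. Put
$E_n^H=\{f^n>Hf_*\}$. Along a subsequence $f^n\to\nu$ and
$f^n\one_{E_n^H}\to\mu_H$ vaguely, for every integer $H$. The measures $\mu_H$
decrease to a measure $\mu\ne0$. The part of $E_n^H$ in a given compact set has
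measure $O(1/H)$. Hence the lower bound gives $\nu\ge\mu+cf_*$, and then
$A[\nu]\ge A[\mu]+cx^{1/6}$.

We multiply the equation for $f^n$ by $\varphi\one_{E_n^H}$, where
$0\le\varphi\in C_c(0,\infty)$, and split $G[f^n]$ in three parts. The triples
contained in $E_n^{H'}$ give $G[f^n\one_{E_n^{H'}}]$. Those with a member outside
$[1/L,L]$ are estimated by \eqref{tails}. In the remaining ones some factor is
bounded, so they give a function bounded by $C(L,H')$. In the limit
\[
\int\varphi A[\nu]\,d\mu_H\le\int\varphi\,dG[\mu_{H'}]+CL^{-1/6}+C(L,H')/H .
\]
Letting $H$, $H'$, $L$ tend to infinity, in this order, we obtain
$A[\nu]\mu\le G[\mu]$. Therefore
\[
\F[\mu]''=G[\mu]-A[\mu]\mu\ge cx^{1/6}\mu .
\]
Thus $\F[\mu]$ is convex. Since $0\le\F[\mu](r)\le Cr$, it follows that
$\int x^{1/6}d\mu<\infty$. Then $r^{1/6}\mu([r/L,Lr])\to0$ as $r\to\infty$ for
each $L$, and \eqref{tails} gives $\F[\mu](r)=o(r)$. A nonnegative convex
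function which vanishes at the origin and is $o(r)$ at infinity is zero. Hence
$\mu=0$, a contradiction.
\end{proof}

\begin{proof}[End of the proof of Proposition \ref{apriori}]
Let $x<\rho$ and let $r$ be the power of $2$ with $r\le x<2r$. We use
\eqref{largest} and denote the largest variable by $p$. In the forced case the
terms with $p\ge\rho$ contribute at most $CI_r\le C/r$, because $f$ is bounded in
$[\rho,\infty)$.

Call a pair $z<q$ regular if $z\ge r/L$, $f_z\le Hf_*(z)$ and $f_q\le Hf_*(q)$.
For fixed $x$ and $p$ the pair lies on one of the lines $q-z=|p-x|$, $q+z=p+x$.
Hence the regular pairs contribute at most
\[
CH^2\sqrt r\int_{r/L}^\infty z^{-7/3}dz\int_{r/2}^\infty f\le C(H,L)/r .
\]
Given $\epsilon>0$, Lemmas \ref{mass} and \ref{UI} allow us to fix $H$ and $L$,
independent of $r$, so that the irregular pairs with $q<\rho$ contribute at most
$\epsilon r^{1/6}$ to $I_r$. Dividing the equation by $A+\sqrt x\gamma$ we get
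$f\le C_1f_*+\mathcal Tf$ a.e. in $(0,\rho)$, where
\[
\mathcal Tv(x)=Cx^{-1/6}\iint_{\text{irregular}}f_zf_q\,
\K_{zq}(v\one_{(q,\rho)})(x)\,dz\,dq .
\]
Let $\|v\|=\sup_rr^{1/6}\int_r^{2r}|v|\one_{(0,\rho)}$, with $r$ ranging over the
powers of $2$. Since $p\ge x/2$, we have $\mathcal Tf_*\le C\epsilon f_*$ and
$\|\mathcal Tv\|\le C\epsilon\|v\|$, with $C$ independent of $\epsilon$. We take
$C\epsilon\le1/2$. Then $v=(f-2C_1f_*)_+$ satisfies $v\le\mathcal Tv$, and
$\|v\|<\infty$ by Lemma \ref{mass}. Therefore $v=0$ a.e. in $(0,\rho)$.
\end{proof}

By \eqref{largest} we now have $c\le xG(x)\le C$ at every $x<\rho$. From now on
we use the representative $f=(G+s)/(A+\sqrt x\gamma)$ in $(0,\rho)$. Then the
equation and the bounds of Proposition \ref{apriori} hold at every point.

\section{Monotonicity.}

\subsection{Decomposition of the collision operator.}
In this subsection and the next one $f$ is any spectrum with $f\le Cf_*$. For
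$0<\sigma\le x$ define
\[
R_\sigma(d)=\int_\sigma^\infty f_qf_{q+|d|}\,dq,\qquad
T_\sigma(x)=\int_\sigma^xf_qf_{x+\sigma-q}\,dq .
\]
We write $\Phi=\int_0^\infty\prod_j\one_{\{x_j>\sigma\}}\,d\sqrt\sigma$. Then
$G(x)=\int_0^xG_\sigma(x)\,d\sqrt\sigma$ and
$A(x)=\int_0^xA_\sigma(x)\,d\sqrt\sigma$, where
\begin{equation}\label{layers}
G_\sigma(x)=\int_\sigma^\infty R_\sigma(x-t)f_t\,dt,\qquad
A_\sigma(x)=2\int_0^{x-\sigma}R_\sigma+\int_\sigma^xT_\sigma .
\end{equation}
Let $S(x)=G_x(x)=\int_0^\infty R_x(d)f_{x+d}\,dd$. Sorting the configurations
according to their smallest frequency $z$, we also have
\begin{align*}
G_\sigma(x)&=S(x)+\int_\sigma^xf_z\big(T_z(x)+2R_z(x-z)\big)dz,\\
A_\sigma(x)&=\int_\sigma^x\Big(4f_z\int_z^xf+2R_z(x-z)-T_z(x)\Big)dz .
\end{align*}
With $u=f-1$ and $q'=x+z-q$ this gives
\begin{equation}\label{sorted}
G_\sigma(x)-A_\sigma(x)=S(x)+\int_\sigma^x\Big(u_zB_z
+2\int_z^x(u_qu_{q'}-1)\,dq\Big)dz,
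\end{equation}
where
\begin{align}
B_z&=T_z(x)+2R_z(x-z)-4\int_z^xf\label{B}\\
&=\int_z^x(u_qu_{q'}-1)\,dq+2R_z(x-z)-2\int_z^xf.\notag
\end{align}

\subsection{A maximum principle for two points.}

\begin{proposition}\label{two}
Let $0<x<y$ and $\Lambda\ge1$. Suppose that $f(b)\le\Lambda f(a)$ whenever $a<b$,
that $f\ge1$ in $(0,y)$, and that $f\le\Lambda$ in $(x,\infty)$. Then
\[
\frac{G(y)}\Lambda-A(y)\le\sqrt{\frac yx}\,\big(G(x)-A(x)\big)
-\frac{\Lambda-1}{50\Lambda}\,x^{5/2}.
\]
\end{proposition}

\begin{proof}
Put $\delta=y-x$, $P_\sigma=G_\sigma(x)-A_\sigma(x)$ and
$P'_\sigma=G_\sigma(y)/\Lambda-A_\sigma(y)$. For $x<\sigma<y$ we have
$G_\sigma(y)/\Lambda\le\int_0^{y-\sigma}R_\sigma+S(x)$, and hence
$P'_\sigma\le S(x)$. Using
$\sqrt x\,S(x)=G(x)-A(x)+\int_0^x(S(x)-P_\sigma)\,d\sqrt\sigma$ we deduce
\begin{gather}
\frac{G(y)}\Lambda-A(y)\le\sqrt{\frac yx}\,\big(G(x)-A(x)\big)
-\int_0^xM_\sigma\,d\sqrt\sigma,\label{M}\\
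M_\sigma=P_\sigma-P'_\sigma-\big(\sqrt{y/x}-1\big)\big(S(x)-P_\sigma\big).\notag
\end{gather}
We fix $\sigma<x$ and write $\xi=x-\sigma$, $R=R_\sigma$, $N=\int_\sigma^xu\ge0$.
Notice that $R(d')\le\Lambda R(d)$ for $0\le d\le d'$. Let
\[
e(d)=\Lambda f_{x+d}-f_{y+d}\ge0,\qquad Y=\int_0^\infty Re .
\]

We first estimate $P_\sigma-P'_\sigma$. By \eqref{layers},
\[
\Lambda G_\sigma(x)-G_\sigma(y)=\int_\sigma^xf_t\big[\Lambda R(x-t)-R(y-t)\big]dt
-\int_x^yf_tR(y-t)\,dt+Y .
\]
The bracket is nonnegative. Using $f_t\ge1$ in the first integral and
$f_t\le\Lambda$ in the second one, we obtain
\[
\Lambda G_\sigma(x)-G_\sigma(y)\ge(\Lambda-1)\int_\delta^{\xi+\delta}R
-\Lambda\int_\xi^{\xi+\delta}R+Y .
\]
Moreover $A_\sigma(y)-A_\sigma(x)=2\int_\xi^{\xi+\delta}R+\int_x^yT_\sigma$. In
$(x,y)$ we have $T_\sigma\ge\xi+2N$, because $ab\ge a+b-1$ for $a,b\ge1$. Hence
\begin{equation}\label{gain}
P_\sigma-P'_\sigma\ge\frac{\Lambda-1}\Lambda\int_\delta^{\xi+\delta}R
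+\frac Y\Lambda+\delta(\xi+2N).
\end{equation}

We now estimate $S(x)-P_\sigma$. Let $v(d)=(1-f_{x+d})_+$ and $X=\int_0^\xi Rv$.
By \eqref{B}, $B_z\ge-(x-z)-2\int_z^xf_q\,v(q-z)\,dq$. Since $0\le u_z\le f_z$,
\eqref{sorted} gives $S(x)-P_\sigma\le\xi^2+\xi N+2X$. As
$\sqrt{y/x}-1\le\delta/(2x)$ and $\xi\le x$,
\begin{equation}\label{cost}
\big(\sqrt{y/x}-1\big)\big(S(x)-P_\sigma\big)\le
\frac\delta2(\xi+N)+\frac\delta xX .
\end{equation}
The function $v$ vanishes in $(0,\delta)$, so $X=0$ if $\delta\ge\xi$, and
$X\le\int_\delta^{\xi+\delta}R$ in any case. Moreover
$f_{y+d}\ge f_{x+d}-e(d)/\Lambda$, whence $v(d+\delta)\le v(d)+e(d)/\Lambda$.
Iterating this inequality,
\[
X\le\frac1\Lambda\int_0^\xi e(t)\sum_{j\ge1,\ t+j\delta<\xi}R(t+j\delta)\,dt
\le\frac\xi\delta\,Y .
\]
We use the second bound for $X/\Lambda$ and the first one for
$(1-1/\Lambda)X$. Then \eqref{gain} and \eqref{cost} yield
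\[
M_\sigma\ge\frac{\delta\xi}2+\frac{\Lambda-1}\Lambda
\Big(1-\frac\delta x\Big)_+\int_\delta^{\xi+\delta}R .
\]
If $\delta\ge x/4$, the first term gives
$\int_0^xM_\sigma\,d\sqrt\sigma\ge x^{5/2}/12$. If $\delta<x/4$ and $\sigma<x/4$,
then $R\ge x/4$ in $[x/4,x/2]\subset[\delta,\xi+\delta]$. In this case the second
term gives $\int_0^xM_\sigma\,d\sqrt\sigma\ge\frac3{128}(1-1/\Lambda)x^{5/2}$.
The result follows from \eqref{M}.
\end{proof}

\subsection{Application to stationary solutions.}
We return to the solution $f$ of Section 3, and define
$\Lambda(t)=\sup_{x\le y<t}f(y)/f(x)$. This is bounded for $t\le\rho$ by
Proposition \ref{apriori}. Let $\Lambda_0=\Lambda(\infty)$ in the global case and
$\Lambda_0=\lim_{t\to0}\Lambda(t)$ in the forced case.

\begin{lemma}\label{mono}
We have $\Lambda_0=1$.
\end{lemma}

\begin{proof}
Suppose that $\Lambda_0>1$. We take $t_n=\infty$ in the global case and
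$t_n\to0$ in the forced case, and we choose $x_n<y_n<t_n/n$ with
$f(y_n)/f(x_n)\to\Lambda_0$. By Proposition \ref{apriori}, $y_n/x_n$ is bounded.
Put
\[
\alpha_n=\frac{f(y_n)}{\Lambda(t_n)},\qquad
\Lambda_n=\frac{\Lambda(t_n)f(x_n)}{\alpha_n}\ge\Lambda(t_n),\qquad
h_n=\frac{f\one_{(0,t_n)}}{\alpha_n}.
\]
Then $h_n$ satisfies the hypotheses of Proposition \ref{two} with
$x_n,y_n,\Lambda_n$. Moreover $\Lambda_n\to\Lambda_0$, and both $f(x_n)/\alpha_n$
and $f(y_n)/(\Lambda_n\alpha_n)$ tend to $1$. By \eqref{largest} and
\eqref{tails}, the truncation at $t_n$ changes $G$ by $o(x_n^{-1})$ and $A$ by
$o(x_n^{1/6})$ at the points $x_n,y_n$. The terms $s$ and $\sqrt x\gamma$ are of
these same orders. Since $\alpha_n$ is comparable to $x_n^{-7/6}$, the equation
at $x_n$ and $y_n$ gives
\[
G[h_n](x_n)-A[h_n](x_n)=o(x_n^{5/2}),\qquad
\frac{G[h_n](y_n)}{\Lambda_n}-A[h_n](y_n)=o(x_n^{5/2}).
\]
This contradicts Proposition \ref{two}.
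\end{proof}

\section{Monotone solutions with constant flux.}

\subsection{Statement of the result.}
Let $\mathcal S_J$ be the set of nonincreasing spectra $f$ which lie between two
positive multiples of $f_*$ and satisfy $\F[f](r)=Jr$ for all $r>0$. For such $f$
the functions $G$ and $A>0$ are continuous, by dominated convergence, and $f=G/A$
a.e. Being monotone, $f$ is then continuous, and $Q(f)=0$ everywhere.

\begin{proposition}\label{touch}
Suppose that $f\in\mathcal S_J$, $f\ge f_*$ and $f(1)=1$. Then $J=c_K$.
\end{proposition}

\subsection{Proof of the result.}
Let $v=f-f_*\ge0$ and $u=f-1$. For any functional $X$ we write
$\Delta X=X[f]-X[f_*]$. Since $\Delta Q(1)=0$ and $\Delta\F(r)=(J-c_K)r$, we have
\begin{equation}\label{identity}
\frac{15}4\Big(\Delta Q(1)-\frac45\Delta\F(1)\Big)
+\int_0^1\Delta\F(r)\,r^{-5/3}dr=0 .
\end{equation}
We will bound the left side from below by the integral of $v$ against a positive
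kernel. For $0<z<1$ let $b(z)$ be the value of \eqref{B} for $f_*$ at $x=1$, and
define
\begin{align*}
\Theta(z)&=2\iint_{z<q<p}(q-z-|p-1|)_+\,f_*(q)f_*(p),\\
\Psi(z)&=2\iint_{z<q<p}\Big(1-\frac{p-q}z\Big)_+^{1/2}(p-q\vee1)_+\,f_*(q)f_*(p).
\end{align*}
By \eqref{Gr},
$\iint\mathcal G_1f_*(q)f_*(p)\,dq\,dp=\sqrt z\,(\Theta+\Psi)(z)$.

\begin{lemma}\label{L1}
We have
\[
\Delta Q(1)-\frac45\Delta\F(1)\ge\int_0^1\sqrt y\,v_y
\Big[b(y)-\frac45(\Theta+\Psi)(y)+\frac83y^{11/6}\Big]dy .
\]
\end{lemma}

\begin{proof}
We take $x=1$ in \eqref{sorted} and integrate in $\sigma$. For both $f$ and $f_*$
this gives
\begin{equation}\label{Q1}
Q(1)=S+\int_0^1\sqrt z\,\Big(u_zB_z+2\int_z^1(u_qu_{q'}-1)\,dq\Big)dz ,
\end{equation}
with $S=S(1)$. We split $\F(1)=\F^>+\F^<$ according to whether $z>1$ or $z<1$.

\smallskip
\emph{Step 1. The triples with $z>1$.} We have
\[
S=2\iint_{1<z<q}f_zf_qf_{z+q-1},\qquad
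\F^>=2\iint_{1<z<q}f_zf_q\int_0^1\sqrt w(1-w)f_{z+q-w}\,dw .
\]
In both expressions we use
$\Delta(f_zf_qf_p)=\Delta(f_zf_q)f_p+f_*(z)f_*(q)v_p$. Since $f$ decreases and
$\int_0^1\sqrt w(1-w)\,dw=4/15$, the first part of $\Delta\F^>$ is at most $4/15$
times the first part of $\Delta S$. The second parts are
\[
\int_1^\infty v_pV(p+1)\,dp\quad\text{and}\quad
\int_1^\infty v_p\int_0^1\sqrt w(1-w)V(p+w)\,dw\,dp,
\]
where $V(t)=2\int_1^{t/2}f_*(z)f_*(t-z)\,dz$ for $t>2$ and $V(t)=0$ otherwise. We
have $V(p+w)\le2^{7/6}V(p+1)$, and $2^{7/6}\cdot4/15<1$. Hence
$\Delta S\ge\Delta\F^>\ge0$.

\smallskip
\emph{Step 2. The flux of the triples with $z<1$.} Now we use
\[
\Delta(f_zf_qf_p)=v_zf_*(q)f_*(p)+f_z\,\pi(q,p),\qquad
\pi(q,p)=f_qv_p+v_qf_*(p)\ge0 .
\]
The first term gives $\int_0^1\sqrt z\,v_z(\Theta+\Psi)\,dz$. In the part of the
second term which contains $\sqrt{w_+}$ we take $w=z-(p-q)$ as variable, use
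$f_z\le f_w$, and rename $w$ as $z$. The second term is then bounded by
$2\int_0^1\sqrt z\,f_z\iint_{z<q<p}t_z\,\pi$, where
\[
t_z(q,p)=(q-z-|p-1|)_++(p-q\vee1)_+\one_{\{p-q<q\wedge1-z\}} .
\]
For $p<1$ only the first summand is present. For $p>1$ we have
$t_z\le(q\wedge1-z)\one_{\{p<1+q-z\}}$.

Put $\xi=1-z$. For $z<y<1$ put $d=y-z$ and $y'=1-d$, and let $\hat f=f(y')$ if
$y'<y$ and $\hat f=f_*(y')$ otherwise. Write
$\iint t_z\pi=\int_z^\infty v_yC_z(y)\,dy$. Adding the contributions of $y=p$ and
of $y=q$, and using that $f$ and $f_*$ decrease, we find
\begin{align*}
C_z(y)&\le\xi^2f(y-\xi)+\xi^2f_*(y)&&(y>1),\\
C_z(y)&\le f(y')\frac{(y-y')_+^2}2+f_*(y')\frac{d^2-(y-y')_+^2}2+d^2
\le\frac{d^2}2\hat f+d^2&&(y<1).
\end{align*}

\smallskip
\emph{Step 3. The collision term.} In \eqref{Q1} we have
$\Delta(u_zB_z)=v_zb(z)+u_z\Delta B_z$. We expand each product of two values of
$f$ as in the definition of $\pi$, with $q$ the smaller variable. This gives
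$\Delta B_z=2\int_z^\infty v_yD_z(y)\,dy$, where
\[
D_z(y)=f(y-\xi)+f_*(y+\xi)\quad(y>1),\qquad
D_z(y)=\hat f+f_*(1+d)-2\quad(y<1).
\]
In the same way $\Delta\int_z^1u_qu_{q'}\,dq=2\int_z^1v_y(\hat f-1)\,dy$.
Together with Steps 1 and 2 we obtain
\begin{multline}\label{collect}
\Delta Q(1)-\frac45\Delta\F(1)\ge
\int_0^1\sqrt z\,v_z\Big[b-\frac45(\Theta+\Psi)\Big]dz\\
+2\int_0^1\sqrt z\int_z^\infty v_yE_z(y)\,dy\,dz ,
\end{multline}
where $E_z=u_zD_z+2(\hat f-1)\one_{\{y<1\}}-\frac45f_zC_z$.

Let $y>1$. Since $f_z\ge1/z$, we have $u_z\ge\xi f_z$. As $f_*$ is log-convex,
\[
\frac{E_z(y)}{\xi f_z}\ge\frac15f_*(y-\xi)+f_*(y+\xi)-\frac45f_*(y)
\ge\Big(\frac2{\sqrt5}-\frac45\Big)f_*(y)\ge0 .
\]

Let $y<1$, and put $\ell=f_*(1+d)+f_*(1-d)-2$. Since $f_*''$ is convex,
$\ell\ge\frac{91}{36}d^2$. Also $\ell\ge d^2f_*(1-d)$, because the inequality of
the means gives $(1+d)(1-d)^{-1/6}+(1+d)^{-7/6}\ge2$. As $\hat f\ge f_*(1-d)$, we
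deduce
\[
D_z-\frac45C_z\ge\ell-\frac25d^2f_*(1-d)-\frac45d^2
\ge\frac35\ell-\frac45d^2\ge\frac{43}{60}d^2 .
\]
Moreover $\hat f\ge1/(1-d)$, so that $\hat f-1\ge d\hat f$ and
\[
2(\hat f-1)-\frac45C_z\ge\Big(2d-\frac65d^2\Big)\hat f\ge\frac{43}{60}d^2 .
\]
Since $f_z=u_z+1$, it follows that
$E_z(y)\ge\frac{43}{60}d^2f_z\ge\frac{43}{60}(y-z)^2z^{-7/6}$. Finally
\[
2\cdot\frac{43}{60}\int_0^yz^{-2/3}(y-z)^2dz
=\frac{43}{30}\cdot\frac{27}{14}\,y^{7/3}\ge\frac83y^{7/3},
\]
and the lemma follows from \eqref{collect}.
\end{proof}

\begin{lemma}\label{L2}
We have
\[
\int_0^1\Delta\F(r)\,r^{-5/3}dr\ge\int_0^{1/2}\sqrt y\,v_y
\Big[4.65-9y^{11/6}+\int_y^1\frac{\Theta(t)}t\,dt\Big]dy .
\]
\end{lemma}

\begin{proof}
All the terms in $\Delta\F$ are nonnegative. We keep only the first term of
\eqref{Gr}, the part which is linear in $v$, and the values $v_y$ with $y<1/2$.
The case $y=z$ contributes
$\sqrt y\int_y^1r^{2/3}\Theta(y/r)r^{-5/3}dr=\sqrt y\int_y^1\Theta(t)\,dt/t$.

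For the other two cases let $d=q-z$. If $p+d\le1$, then
\[
\int_0^1(d-|p-r|)_+r^{-5/3}dr=\sum_{k\ge1}b_kd^{2k}p^{1/3-2k},\qquad
b_k=-9\binom{1/3}{2k}>0 .
\]
We keep three terms, with $b_1=1$, $b_2=\frac{10}{27}$, $b_3=\frac{154}{729}$.
Then $2b_k\int_0^qz^{-2/3}(q-z)^{2k}dz=\beta_kq^{2k+1/3}$, where
\[
\beta_1=\frac{27}7,\qquad\beta_2=\frac{108}{91},\qquad\beta_3=\frac{297}{494}.
\]
The case $y=p$, integrated over $q<y$, contributes at least
$\sqrt y\sum\beta_k/(2k+\frac16)$. The case $y=q$, integrated over $y<p<1-y$,
contributes at least
\[
\sqrt y\sum_{k=1}^3\frac{\beta_k}{2k-\frac16}
\Big[1-\Big(\frac y{1-y}\Big)^{2k-1/6}\Big].
\]
To conclude we use $\frac1{2k+1/6}+\frac1{2k-1/6}>\frac1k$ and
$\frac y{1-y}\le2y\le1$, together with
\[
\sum_{k=1}^3\frac{\beta_k}k>4.65,\qquad
2^{11/6}\sum_{k=1}^3\frac{\beta_k}{2k-\frac16}<3.57\cdot2.52<9 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{touch}]
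By \eqref{identity} and Lemmas \ref{L1} and \ref{L2} we have
$\int_0^1\sqrt y\,v_y\,\Xi(y)\,dy\le0$, where
\[
\Xi(y)=\frac{15}4b-3\Theta-3\Psi+10y^{11/6}
+\Big[4.65-9y^{11/6}+\int_y^1\frac{\Theta(t)}t\,dt\Big]\one_{\{y<1/2\}} .
\]
We show that $\Xi>0$, using Lemma \ref{theta}. Since
$y\Theta'(y)=\Theta(y)-\Theta(0)+\int_0^yt\Theta''$, part (i) of that lemma gives
\[
\frac{15}4b-3\Theta=-\frac52\Theta(0)-\frac43\Theta(y)
+\frac52\int_0^yt\,\Theta''(t)\,dt+\frac{15}4y^2\Theta''(y).
\]
By convexity $\Theta(y)\le\Theta(0)(1-y)$. Parts (ii)--(iv) then yield
\begin{equation}\label{poly}
\frac{15}4b-3\Theta-3\Psi\ge-\frac{23}4+2y+\frac{61}4y^2-\frac{55}6y^3 .
\end{equation}

For $y\ge1/2$ we use $y^{11/6}\ge y^2$ and get
$\Xi\ge-\frac{23}4+2y+\frac{101}4y^2-\frac{55}6y^3$. This polynomial increases in
$[0,1]$ and equals $5/12$ at $y=1/2$.

For $y<1/2$ we use $\Theta(t)\ge\frac34(1-t)^2+\frac13(1-t)^3$, which follows
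from (ii). It gives
\[
\int_y^1\frac{\Theta(t)}t\,dt\ge\frac{13}{12}\log\frac1y-\frac{125}{72}
+\frac52y-\frac78y^2 .
\]
Combining this with \eqref{poly} and with $\log(1/y)\ge1+\log7-7y$, we obtain
\[
\Xi(y)\ge\frac{13}{12}\log\frac1y-2.84+4.5y+9.7y^2\ge0.35-3.1y+9.7y^2 .
\]
The last polynomial has negative discriminant.

Thus $\Xi>0$, and $v=0$ in $(0,1)$. By \eqref{tails}, $\F[f](r)/r\to c_K$ as
$r\to0$. Hence $J=c_K$.
\end{proof}

\subsection{Proof of Theorems \ref{T1} and \ref{T2}.}
We first show that $\mathcal S_J$ consists only of $(J/c_K)^{1/3}f_*$. Let
$f\in\mathcal S_J$ and $\theta=\inf f/f_*>0$, and choose $\lambda_n$ with
$f^{\lambda_n}(1)\to\theta$. By Helly's theorem a subsequence of $f^{\lambda_n}$
converges at every point to some $h$, and $h\in\mathcal S_J$ by dominated
convergence. We have $h\ge\theta f_*$ and $h(1)=\theta$. Proposition \ref{touch},
applied to $h/\theta$, gives $J=c_K\theta^3$. Therefore $f\ge\theta f_*$ and
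$\F[f]=\F[\theta f_*]$. If $f>\theta f_*$ in an interval, $\F[f]$ would be
strictly larger at its midpoint. Hence $f=\theta f_*$.

Let now $f$ be a nonzero solution as in Theorem \ref{T1}. By Proposition
\ref{apriori} and Lemma \ref{mono} it belongs to $\mathcal S_J$, and Theorem
\ref{T1} follows.

Finally let $f$ be as in Theorem \ref{T2}, and let $\lambda_n\to0$. By Lemma
\ref{mono} the quotient of $f(x)$ and the nonincreasing function
$\inf_{(0,x]}f$ tends to $1$ as $x\to0$. By Helly's theorem and Proposition
\ref{apriori}, a subsequence of $f^{\lambda_n}$ converges at every point to a
nonincreasing $h$ with $cf_*\le h\le Cf_*$. By \eqref{tails},
$\F[h](r)=\lim\F(\lambda_nr)/\lambda_n=Jr$. Hence $h=(J/c_K)^{1/3}f_*$, and
\[
\lambda_n^{7/6}f(\lambda_n)=f^{\lambda_n}(1)\to(J/c_K)^{1/3}
\]
along this subsequence. Since the sequence $\lambda_n$ was arbitrary, Theorem
\ref{T2} is proved. \qed

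\section{Open problems.}

The results above describe the steady states. They do not construct them for a
given force, and they leave the following questions open.

\begin{itemize}
\item Does every solution with non interacting condensate, starting from bounded
data, develop the asymptotics of Theorem \ref{T2} after blow-up? Proposition
\ref{two} does not use stationarity, but \eqref{identity} does.

\item Are there purely singular measures with constant flux? Lemma \ref{ground}
needs a positive density.

\item What are the solutions with constant flux without the assumption of
isotropy? The sign of \eqref{Gr} is then lost.
\end{itemize}

\section{Auxiliary results.}

\begin{lemma}\label{clt}
Let $u\le M/\eta$ be a probability density supported in an interval of length
$\eta$, and let $\varrho=u*u(-\cdot)$. There are $N$ and $c>0$, depending only on
$M$, such that $\varrho^{*N}\ge c/\eta$ in $[-\eta,\eta]$.
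\end{lemma}

\begin{proof}
We may assume $\eta=1$. Then $\varrho\le M$ is supported in $[-1,1]$, and
$\hat\varrho=|\hat u|^2\ge0$. We have $\hat\varrho(\xi)\ge1-\xi^2/2$ and
$\int\hat\varrho\le2\pi M$. For a small $\kappa=\kappa(M)$ and any $|\xi|\ge1$,
the set of $t\in[-1,1]$ with $\cos t\xi>1-2\kappa$ has measure at most $1/(2M)$.
Hence $\hat\varrho(\xi)\le1-\kappa$ for $|\xi|\ge1$. For $|t|\le1$ we obtain
\[
2\pi\varrho^{*N}(t)\ge\cos1\int_{-1}^1(1-\xi^2/2)^Nd\xi-2\pi M(1-\kappa)^{N-1},
\]
which is positive for large $N$.
\end{proof}

\begin{lemma}\label{theta}
The functions $b,\Theta,\Psi$ of Section 5 satisfy, for $0<z<1$:
\begin{itemize}
\item[(i)] $b=z^2\Theta''+\frac23z\Theta'-\frac29\Theta$;
\item[(ii)] $\Theta''\ge\frac72-2z$ and $\Theta(1)=\Theta'(1)=0$;
\item[(iii)] $\Theta(0)<\frac32$;
\item[(iv)] $\Psi\le\frac34z^2$.
\end{itemize}
\end{lemma}

\begin{proof}
Here $T_z$ and $R_z$ are computed with $f_*$, and $\xi=1-z$. By homogeneity
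\[
2\iint_{z<q<p}(q-z-|p-r|)_+f_*(q)f_*(p)=r^{2/3}\Theta(z/r).
\]
At $r=1$ the second derivative of the left side with respect to $r$ is $b(z)$,
which proves (i). The second derivative with respect to $z$ is
$\Theta''(z)=T_z(1)+2R_z(\xi)$. Let $a=1-\xi/2$. The inequality of the means
gives $T_z(1)\ge\xi a^{-7/3}\ge\xi$ and
$2R_z(\xi)\ge\frac32a^{-4/3}\ge\frac32+\xi$. Moreover $\Theta$ and $\Theta'$ are
integrals over a region which disappears as $z\to1$. This proves (ii).

To prove (iii), notice that for $f=x^{-\nu}$ and $x=1$ the quantity \eqref{B}
tends, as $z\to0$, to
\[
2\int_0^{1/2}f_d(f_{1+d}+f_{1-d}-2)\,dd+2\int_{1/2}^\infty f_df_{1+d}\,dd
-4\int_{1/2}^1f_d\,dd .
\]
This is analytic for $1/2<\operatorname{Re}\nu<3$. For $\nu<1$ it equals
$\mathrm B(1-\nu,1-\nu)+2\mathrm B(1-\nu,2\nu-1)-4/(1-\nu)$, where $\mathrm B$ is
the Beta function. Continuing to $\nu=7/6$ we get
\[
b(0^+)=24-12\,\Gamma(\tfrac56)\Big[\frac{\Gamma(5/6)}{\Gamma(2/3)}
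+\frac{\Gamma(4/3)}{\Gamma(7/6)}\Big]=-0.3296\ldots
\]
We have used $\Gamma(\frac56)=1.128787$, $\Gamma(\frac23)=1.354118$,
$\Gamma(\frac43)=0.892980$ and $\Gamma(\frac76)=0.927719$, to six decimals. Since
$\Theta''=b+4\int_z^1f_*=O(z^{-1/6})$, part (i) gives
$\Theta(0)=-\frac92b(0^+)<\frac32$.

For (iv) we fix $m=p-q<z$ and integrate in $q$. The region $q>1$ gives at most
$m\int_1^\infty q^{-7/3}dq=\frac34m$. In the region $q<1<p$ we have
$q>z\vee(1-z)\ge1/2$, so it gives at most $2^{7/6}m^2/2$. Therefore
\[
\Psi(z)\le2\int_0^z\sqrt{1-m/z}\,\Big(\frac34m+2^{1/6}m^2\Big)dm
=\frac25z^2+2^{1/6}\frac{32}{105}z^3\le\frac34z^2 .\qedhere
\]
\end{proof}

\begin{thebibliography}{EMV2}

\bibitem[BZ]{BZ} A. M. Balk, V. E. Zakharov, \emph{Stability of weak-turbulence
Kolmogorov spectra}, Amer. Math. Soc. Transl. Ser. 2, 182 (1998), 31--82.

\bibitem[CDG]{CDG} C. Collot, H. Dietert, P. Germain, \emph{Stability and
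cascades for the Kolmogorov-Zakharov spectrum of wave turbulence}, Arch. Ration.
Mech. Anal. 248 (2024), Paper No. 7.

\bibitem[CKN]{CKN} G. Costa, G. Krstulovic, S. Nazarenko, \emph{Stability of
inverse cascade in NLS wave turbulence}, arXiv:2610.19935.

\bibitem[DH]{DH} Y. Deng, Z. Hani, \emph{Full derivation of the wave kinetic
equation}, Invent. Math. 233 (2023), 543--724.

\bibitem[DNPZ]{DNPZ} S. Dyachenko, A. C. Newell, A. Pushkarev, V. E. Zakharov,
\emph{Optical turbulence: weak turbulence, condensates and collapsing filaments
in the nonlinear Schr\"odinger equation}, Physica D 57 (1992), 96--160.

\bibitem[EMV1]{EMV1} M. Escobedo, S. Mischler, J. J. L. Vel\'azquez, \emph{On the
fundamental solution of a linearized Uehling-Uhlenbeck equation}, Arch. Ration.
Mech. Anal. 186 (2007), 309--349.

\bibitem[EMV2]{EMV2} M. Escobedo, S. Mischler, J. J. L. Vel\'azquez,
\emph{Singular solutions for the Uehling-Uhlenbeck equation}, Proc. Roy. Soc.
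Edinburgh Sect. A 138 (2008), 67--107.

\bibitem[EV1]{EV1} M. Escobedo, J. J. L. Vel\'azquez, \emph{Finite time blow-up
and condensation for the bosonic Nordheim equation}, Invent. Math. 200 (2015),
761--847.

\bibitem[EV2]{EV2} M. Escobedo, J. J. L. Vel\'azquez, \emph{On the theory of weak
turbulence for the nonlinear Schr\"odinger equation}, Mem. Amer. Math. Soc. 238
(2015), no. 1124.

\bibitem[FLNV]{FLNV} M. A. Ferreira, J. Lukkarinen, A. Nota, J. J. L.
Vel\'azquez, \emph{Non-power law constant flux solutions for the Smoluchowski
coagulation equation}, SIAM J. Math. Anal. 56 (2024).

\bibitem[FS]{FS} R. L. Frank, R. Seiringer, \emph{Non-linear ground state
representations and sharp Hardy inequalities}, J. Funct. Anal. 255 (2008),
3407--3430.

\bibitem[KNV]{KNV} A. Kiselev, F. Nazarov, A. Volberg, \emph{Global
well-posedness for the critical 2D dissipative quasi-geostrophic equation},
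Invent. Math. 167 (2007), 445--453.

\bibitem[Lu]{Lu} X. Lu, \emph{The Boltzmann equation for Bose-Einstein particles:
condensation in finite time}, J. Stat. Phys. 150 (2013), 1138--1176.

\bibitem[W]{W} J. Wang, \emph{Global stability of the Kolmogorov-Zakharov
spectrum for the wave kinetic equation}, arXiv:2610.34359.

\bibitem[ZLF]{ZLF} V. E. Zakharov, V. S. L'vov, G. Falkovich, \emph{Kolmogorov
Spectra of Turbulence I: Wave Turbulence}, Springer, 1992.

\bibitem[ZSKN]{ZSKN} Y. Zhu, B. Semisalov, G. Krstulovic, S. Nazarenko,
\emph{Direct and inverse cascades in turbulent Bose-Einstein condensates}, Phys.
Rev. Lett. 130 (2023), 133001.

\end{thebibliography}
\end{document}
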